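\documentclass[11pt]{article}
\usepackage{times,fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Est}{\mathrm{Est}}

\title{Subquadratic approximate counting up to the uniqueness threshold\\ by subsampling and averaging}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We approximate the partition function of a spin system on a bounded degree graph with $n$ vertices, within a factor $1\pm\eps$, in time $O(n(n/\eps^2)^{1-\delta})$ for a constant $\delta>0$. Our main assumption is that the total influence of one vertex on the others is bounded under every pinning. It holds for the hard-core model throughout the uniqueness region, for matchings at any activity and for colorings with $11\Delta/6$ colors. The method expands ratios of partition functions around a local approximation, subsamples the expansion without bias, and averages. It also gives perfect samples of one spin in constant expected time, and of the whole system in linear expected time.
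\end{abstract}

\section{Introduction}
Partition functions of spin systems appear in statistical physics, in graphical models and in combinatorial enumeration. The standard example is the hard-core model, where $Z=\sum_I\lambda^{|I|}$ and $I$ ranges over the independent sets of a graph of maximum degree $\Delta$. Here $Z$ can be approximated in polynomial time when $\lambda$ is below the uniqueness threshold $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^{\Delta}$ \cite{Wei06}, and the problem is NP-hard above it \cite{SS14}. Below the threshold, an approximate sample costs only $O(n\log n)$ operations \cite{CLV21a}.

Counting has remained much more expensive than sampling. The reductions from one to the other \cite{JVV86,SVV09} use about $n/\eps^2$ samples at best, for a total cost of order $n^2/\eps^2$ up to logarithms. In this paper we lower both exponents, for every $\lambda<\lambda_c(\Delta)$ and for a large class of other models.

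The deterministic algorithm of \cite{Wei06} is subquadratic when $\lambda$ is well below $\Delta^{-2}$. Anand, Feng, Freifeld, Guo and Wang \cite{AFF25} studied the quadratic barrier explicitly and reached $\lambda=o(\Delta^{-3/2})$. The best range we know of, $\lambda<1/(\Delta-1)$, is due to Chen, Chen, Liu and Zhang \cite{CCLZ26}, who treat several other models as well. This left open whether subquadratic counting is possible up to $\lambda_c$. The two bounds differ by a factor tending to $e$ for large $\Delta$, and they are $1/2$ and $4$ when $\Delta=3$. Both works rely on fast samplers for a single spin. Such samplers were available under conditions stronger than uniqueness, or on graphs of subexponential growth \cite{AJ22,LWY25}; see also \cite{FGY22}. In another direction, Chen, Feng, Guo, Zhang and Zou \cite{CFG25}, building on \cite{Moi19}, obtained deterministic algorithms with a large polynomial running time from a condition called coupling independence. Finally, the exponent $3/2$ has been reached for spanning trees of sparse graphs \cite{LPY25,LY26}, by methods specific to determinants.

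Our method resembles an idea that El Karoui and d'Aspremont \cite{EA09} used for eigenvectors. They replace a matrix by cheap, unbiased subsampled copies. In a perturbative regime, the leading error is linear in the subsampling noise, so averaging over copies removes it. We apply subsampling and averaging to ratios of partition functions, which raises two difficulties. First, nothing is small near the uniqueness threshold, so a perturbative regime has to be created. We do so by expanding around a local approximation, and by writing the first order term as an optimal transport, which makes the $\ell_1$ norm of its coefficients small. Second, a second order bias would accumulate over the $n$ ratios whose product is $Z$. We remove it by subsampling the higher order terms too.

The main result is Theorem~\ref{thm:count}, and Corollary~\ref{cor:ex} lists its consequences for specific models. We assume bounded total influence, also known as $\ell_\infty$ spectral independence \cite{ALO20}. This condition follows immediately from coupling independence, and asks for no decay with distance. We prove that on bounded degree graphs it forces exponential decay, and is in fact equivalent to coupling independence (Theorem~\ref{thm:decay}). We also show that, in the absence of hard constraints, it holds exactly when one spin can be sampled in constant expected time (Corollary~\ref{cor:sample} and Theorem~\ref{thm:converse}).

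\paragraph{Notation.} We write $[q]=\{1,\ldots,q\}$, $d(u,v)$ for graph distance and $\TV$ for total variation distance. The marginal of a measure $\mu$ at a vertex $u$ is $\mu_u$. Constants, including those in $O(\cdot)$, depend only on the parameters $q,\Delta,\beta,C$ introduced below, which are known to the algorithm. Arithmetic operations, comparisons, array accesses and uniform draws from $[0,1]$ have unit cost.

\section{Subsampling}
Let $G$ be a graph on a set $V$ of $n$ vertices, with degrees at most $\Delta$, where $\Delta\ge2$. Each nonempty clique $H$ carries a factor $f_H:[q]^H\to\{0\}\cup[\beta,1]$, where $\beta>0$. Factors may be identically one, and the upper bound is only a normalization. The partition function is
\[
Z=\sum_{\sigma\in[q]^V}\prod_H f_H(\sigma_H).
\]
A \emph{pinning} is an assignment $\tau\in[q]^\Lambda$ with $\Lambda\subseteq V$. Vertices outside $\Lambda$ are \emph{free}. We set
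\[
Z(\tau)=\sum_{\sigma:\ \sigma_\Lambda=\tau}\ \prod_{H\not\subseteq\Lambda}f_H(\sigma_H),
\]
so factors that are entirely pinned are ignored.

\begin{assumption}\label{as:perm}
The system is permissive, that is, $Z(\tau)>0$ for every pinning $\tau$.
\end{assumption}

Let $\mu^\tau$ be the probability measure on $[q]^V$ proportional to the terms of $Z(\tau)$. The Gibbs measure is $\mu=\mu^\emptyset$. For a free vertex $u$, let $g^\tau_u(c)$ be the product of the factors whose only free vertex is $u$, evaluated with spin $c$ at $u$. Then
\begin{equation}\label{eq:marg}
Z(\tau)=\sum_c g_u^\tau(c)Z(\tau,u=c),\qquad
\mu_u^\tau(c)=\frac{g_u^\tau(c)Z(\tau,u=c)}{Z(\tau)} .
\end{equation}
When this probability is positive, conditioning $\mu^\tau$ on $\sigma_u=c$ gives $\mu^{\tau,u=c}$. Positive marginals are at least a constant $b>0$ (Theorem~\ref{thm:marg}).

A \emph{pair located at $v$} is an ordered couple $\alpha=(\tau,\tau')$ of pinnings of the same set which differ exactly at $v$. Its ratio, and its influence on a set $U\subseteq V$, are
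\[
\rho_\alpha=\frac{Z(\tau)}{Z(\tau')},\qquad
I_\alpha(U)=\sum_{u\in U\text{ free}}\TV(\mu_u^\tau,\mu_u^{\tau'}).
\]

\begin{assumption}\label{as:infl}
There is a constant $C\ge1$ such that $I_\alpha(V)\le C$ for every pair $\alpha$.
\end{assumption}

Both assumptions are in force unless we say otherwise.

\subsection{Computational benefits}
Order the vertices as $v_1,\ldots,v_n$ and let $\tau_i$ pin the first $i$ of them to spin $1$. Put $\rho_{i,c}=Z(\tau_{i-1},v_i=c)/Z(\tau_i)$. This is $1$ when $c=1$, and is the ratio of a pair otherwise. Since $Z(\tau_n)=1$, Equation~\eqref{eq:marg} gives
\begin{equation}\label{eq:prod}
Z=\prod_{i=1}^n\ \sum_{c\in[q]}g_{v_i}^{\tau_{i-1}}(c)\,\rho_{i,c}.
\end{equation}
It is therefore enough to estimate $O(n)$ ratios independently, without bias and with relative variance $1/N$, where $N$ is of order $n/\eps^2$. Even with samples of constant cost, plain averaging would spend $N$ operations per ratio. We will spend $O(N^{1-\delta})$. These computations do not communicate with each other, so they can also be distributed.

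\subsection{Local approximations}\label{ss:local}
For a pair $\alpha=(\tau,\tau')$, let $W_\alpha(U)$ be the least expected number of disagreements in $U$ over all couplings of $\mu^\tau$ and $\mu^{\tau'}$. This transport distance is jointly convex in the two measures, obeys the triangle inequality, and is at least $I_\alpha(U)$. For integers $r\ge0$ let
\[
w(r)=\max_v\ \max_{\alpha\text{ located at }v}W_\alpha(\{u: d(v,u)\ge r\}).
\]
Coupling independence is the statement that $w(0)$ is bounded by a constant.

We control $w$ by revealing spins one at a time under an optimal coupling, as was done on spheres in \cite{CLMM23,CFG25}. Here we use annuli and continuous time. Let $\alpha$ be located at $v$, let $R\ge1$ be an integer, and put
\[
A(R)=\{y: R\le d(v,y)<2R\},\qquad T=\log(2\Delta^2).
\]
The \emph{exposure process} on $A(R)$ gives each vertex of $A(R)$ an independent exponential clock of rate one. When the clock of a free vertex $y$ rings, we draw $(c,c')$ from an optimal coupling of the two current marginals at $y$. We add $y=c$ to the first pinning and $y=c'$ to the second. If $c=c'$, we again have a pair located at $v$. Otherwise the process \emph{fails} and stops. Let $\alpha_t$ be the pair at time $t$, with the convention $I_{\alpha_t}\equiv0$ after failure, and let $p(t)$ be the probability of failure by time $t$. We use four facts.

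\begin{enumerate}
\item[(E1)] We have $p'(t)=\Ex I_{\alpha_t}(A(R))$. Indeed, the process is a finite Markov chain whose failure rate in state $\alpha$ is $I_\alpha(A(R))$.

\item[(E2)] The measures associated with the two pinnings at time $t$, stopped at failure, have expectations $\mu^\tau$ and $\mu^{\tau'}$. This holds because each new spin is drawn from the current marginal.

\item[(E3)] After a failure at $y$, the two pinnings differ only at $v$ and $y$. Through one intermediate pinning, they are joined by a pair located at $v$ and a pair located at $y$.

\item[(E4)] Outside an event of probability at most $2^{-R}$, either the process has failed by time $T$, or the two measures of $\alpha_T$ have the same marginal on $\{u:d(v,u)\ge2R\}$.
\end{enumerate}
To see (E4), note that a self-avoiding path from $v$ to distance $2R$ contains $R$ consecutive vertices of $A(R)$, the first at distance $R$ from $v$. There are at most $\Delta^{2R}$ such sequences. The probability that one of them has no ring by time $T$ is at most $\Delta^{2R}e^{-TR}=2^{-R}$. If all of them have a ring and there is no failure, every component of free vertices adjacent to $v$ lies at distance less than $2R$ from $v$. Both measures are products over the components of free vertices, and they agree on those not adjacent to $v$.

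\begin{theorem}\label{thm:decay}
There is an integer $R_0$, depending only on $C$ and $\Delta$, such that for all $r\ge0$
\[
w(r)\le 2\Delta^{2R_0}\,2^{-\lfloor r/(2R_0)\rfloor}.
\]
\end{theorem}

\begin{proof}
The main step is Theorem~\ref{thm:tail}, which shows that a bounded influence cannot sit far from its source. It provides $R_0\ge2$ such that every pair has influence at most $1/(8T)$ on the vertices at distance $R_0$ or more from its location.

Let $\alpha$ be located at $v$ and let $U=\{u:d(v,u)\ge r+2R_0\}$. Run the exposure process on $A(R_0)$ until time $T$. By (E1), it fails with probability at most $1/8$. In that case the transport distance on $U$ is at most $2w(r)$ by (E3), since $U$ is at distance at least $r$ from both $v$ and $y$. Without failure the distance is at most $w(r)$, and by (E4) it is zero outside an event of probability $1/4$. By (E2) and convexity,
\[
w(r+2R_0)\le\left(\tfrac28+\tfrac14\right)w(r)=\tfrac12w(r).
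\]
At most $\Delta^{2R_0}$ vertices are at distance less than $2R_0$ from $v$, so $w(0)\le\Delta^{2R_0}+w(2R_0)\le\Delta^{2R_0}+w(0)/2$. As $w(0)\le n$ is finite and $w$ is nonincreasing, the result follows.
\end{proof}

We now split a partition function along a sphere. Let $\alpha=(\tau,\tau')$ be located at $v$, let $R\ge2$, and let $S$ be the set of free vertices at distance exactly $R$ from $v$. For $s\in[q]^S$, let $\pi_s$ extend $\tau$ by $s$ on $S$ and by spin $1$ on the free vertices at distance less than $R$. Put $Y(s)=Z(\pi_s)>0$. A clique that contains a vertex at distance more than $R$ contains none at distance less than $R$. Hence
\begin{equation}\label{eq:split}
Z(\tau)=\sum_sX(s)Y(s),\qquad Z(\tau')=\sum_sX'(s)Y(s).
\end{equation}
Here $X(s)$ is obtained by multiplying the factors that contain a free vertex but no free vertex beyond distance $R$, and summing over the free spins at distance less than $R$. The quantity $X'(s)$ is the same with $\tau'$ in place of $\tau$. For constant $R$, both are computable in constant time. The marginals of $\mu^\tau$ and $\mu^{\tau'}$ on $S$ are
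\[
\nu(s)=X(s)Y(s)/Z(\tau),\qquad \nu'(s)=X'(s)Y(s)/Z(\tau').
\]
The next proof uses the random ordering argument of \cite{CFG25}.

\begin{theorem}\label{thm:local}
For each constant $\zeta>0$, there is a deterministic rule which, given a pair $\alpha$, computes in constant time a number $\tilde\rho_\alpha$ with $|\log(\tilde\rho_\alpha/\rho_\alpha)|\le\zeta$.
\end{theorem}

\begin{proof}
Take the lexicographically first $s$ with $X(s)>0$. For any ordering $u_1,u_2,\ldots$ of $S$, write $\nu(s)$ and $\nu'(s)$ as products of successive conditional marginals. Those for $\nu$ are positive. Since no $u_i$ is adjacent to $v$, the weights $g$ in \eqref{eq:marg} are the same for both pinnings, so those for $\nu'$ are positive too. All are thus at least $b$, and
\[
\left|\log\frac{\nu(s)}{\nu'(s)}\right|\le\frac1b\sum_iI_{\alpha_i}(\{u_i\}),
\]
where $\alpha_i$ is $\alpha$ with $u_1,\ldots,u_{i-1}$ pinned according to $s$. Average this inequality over a uniform ordering. Given its predecessors, $u_i$ is uniform among $|S|-i+1$ vertices, on which the influence of $\alpha_i$ totals at most $w(R)$. Since $|S|\le\Delta^R$, the left side is at most $w(R)(1+R\log\Delta)/b$. By Theorem~\ref{thm:decay}, this is at most $\zeta$ for a large constant $R$. We take $\tilde\rho_\alpha=X(s)/X'(s)$, which equals $\rho_\alpha\nu(s)/\nu'(s)$.
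\end{proof}

\subsection{A perturbation expansion for ratios}
From now on we fix a constant $R\ge2$ for which the bound of Theorem~\ref{thm:decay} gives $w(R)\le1/100$, and we set
\[
M=\Delta^R,\qquad \eta=\frac1{100M},\qquad \zeta=\frac1{1000M^2}.
\]
Theorem~\ref{thm:local}, applied with this $\zeta$ and with its own radius, defines $\tilde\rho_\alpha$ for every pair. We define the \emph{residual} $z_\alpha$ by
\[
\rho_\alpha=\tilde\rho_\alpha(1+\eta z_\alpha),
\]
and note that $|z_\alpha|\le(e^\zeta-1)/\eta\le1$.

Introduce one indeterminate $x_\alpha$ per pair. For a polynomial $P=\sum_Jc_Jx^J$, where $J$ ranges over multisets of pairs, let
\[
\|P\|=\sum_J|c_J|\,2^{|J|}.
\]
This norm is submultiplicative. The residuals solve a polynomial system that is small in this norm.

\begin{theorem}\label{thm:poly}
There is a constant $K\ge2$ with the following property. Given a pair $\alpha=(\tau,\tau')$, one can compute in constant time a polynomial $P_\alpha$, with at most $K$ terms and degree at most $M+1$, such that
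\[
z_\alpha=P_\alpha(z)\qquad\text{and}\qquad\|P_\alpha\|\le\tfrac12 .
\]
Every pair occurring in $P_\alpha$ is $\alpha$ itself, or consists of two pinnings that extend $\tau$ on $O(1)$ vertices.
\end{theorem}

\begin{proof}
We use \eqref{eq:split} at radius $R$, so that $|S|\le M$. Call $e=(s,s')$ an \emph{edge} if $s,s'\in[q]^S$ differ in exactly one coordinate. We identify it with the pair $(\pi_s,\pi_{s'})$, whose ratio is $\rho_e=Y(s)/Y(s')$.

\paragraph{The reference point.} Let $s_0=(1,\ldots,1)$. Going from $s$ to $s_0$ one coordinate at a time, in a fixed order, gives a set $\Gamma(s)$ of at most $M$ edges with $Y(s)/Y(s_0)=\prod_{e\in\Gamma(s)}\rho_e$. Put
\[
\tilde Y(s)=\prod_{e\in\Gamma(s)}\tilde\rho_e,\qquad D_s(x)=\prod_{e\in\Gamma(s)}(1+\eta x_e).
\]
Then $Y(s)=Y(s_0)\tilde Y(s)D_s(z)$ and $|\log D_s(z)|\le M\zeta$. Let $\tilde\nu$ and $\tilde\nu'$ be the probability vectors proportional to $X\tilde Y$ and $X'\tilde Y$. Define the computable numbers
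\[
k_\alpha=\tilde\rho_\alpha\,\frac{\sum_sX'(s)\tilde Y(s)}{\sum_sX(s)\tilde Y(s)},\qquad
k_e=\tilde\rho_e\,\frac{\tilde Y(s')}{\tilde Y(s)}\quad\text{for } e=(s,s').
\]
By \eqref{eq:split} and the definition of the residuals,
\begin{equation}\label{eq:k}
k_\alpha(1+\eta z_\alpha)=\frac{\sum_s\tilde\nu(s)D_s(z)}{\sum_s\tilde\nu'(s)D_s(z)},\qquad
k_e(1+\eta z_e)=\frac{D_s(z)}{D_{s'}(z)} .
\end{equation}
Each of these numbers $k$ therefore satisfies $|\log k|\le(2M+1)\zeta\le0.3\eta$. In particular, $|k-1|$ and $|1/k-1|$ are at most $\eta/3$.

\paragraph{The first order term.} We have $\nu\ge e^{-2M\zeta}\tilde\nu$ entrywise, so $\TV(\nu,\tilde\nu)\le2M\zeta$, and likewise for $\nu'$ and $\tilde\nu'$. The transport distance from $\tilde\nu$ to $\tilde\nu'$ in the Hamming metric is thus at most $w(R)+4M^2\zeta\le1/50$. We compute an optimal coupling, which is a linear program of constant size, and route its mass along shortest paths. This gives weights $\phi_e\ge0$ on the edges such that $\sum_e\phi_e\le1/50$ and, for every function $h$ on $[q]^S$,
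\begin{equation}\label{eq:flow}
\sum_s(\tilde\nu(s)-\tilde\nu'(s))h(s)=\sum_{e=(s,s')}\phi_e\,(h(s)-h(s')).
\end{equation}

\paragraph{The equation.} Consider the polynomials
\[
\Theta_\alpha=k_\alpha(1+\eta x_\alpha)-1,\qquad \Theta_e=k_e(1+\eta x_e)-1,\qquad B=\sum_s\tilde\nu'(s)D_s .
\]
Apply \eqref{eq:flow} to $h(s)=D_s(z)$ and use \eqref{eq:k}. We find that $\Theta_\alpha B=\sum_{e=(s,s')}\phi_eD_{s'}\Theta_e$ at $x=z$. In other words $\Theta_\alpha(z)=Q(z)$, where
\[
Q=\sum_{e=(s,s')}\phi_eD_{s'}\Theta_e-\Theta_\alpha(B-1).
\]
Hence $z_\alpha=P_\alpha(z)$ for $P_\alpha=(Q+1-k_\alpha)/(\eta k_\alpha)$.

\paragraph{The norm.} Each $\Theta$ has norm at most $\eta/3+2\eta(1+\eta/3)\le3\eta$. Also $\|D_s-1\|\le(1+2\eta)^M-1\le1/40$, so $\|B-1\|\le1/40$. Therefore
\[
\|Q\|\le3\eta\left(\frac1{50}\cdot\frac{41}{40}+\frac1{40}\right)\le\frac\eta7,
\qquad
\|P_\alpha\|\le\left(\frac17+\frac13\right)\left(1+\frac\eta3\right)\le\frac12 .
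\]
The claims on the degree, the number of terms and the pairs that occur can be read from the definition of $Q$.
\end{proof}

The order in which constants are chosen matters. The radius $R$ makes the linear part of $P_\alpha$ small. The nonlinear part has a number of terms that grows with $R$, but each carries an extra factor $\eta$, and Theorem~\ref{thm:local} lets us choose $\eta$ after $R$.

\subsection{Unbiased estimates by subsampling}
We keep at most one term of $P_\alpha=\sum_Jc_Jx^J$, and divide it by the probability of keeping it. The procedure $\Est(\alpha)$ selects $J$ with probability $|c_J|$. With the remaining probability it selects nothing and returns $0$. If $J$ is selected, it returns
\[
\mathrm{sign}(c_J)\prod_{e\in J}\Est(e),
\]
with an independent recursive call for each occurrence of $e$. The empty product is $1$. Branching estimators of this type are classical for linear and nonlinear equations \cite{FL50,McK75}.

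\begin{theorem}\label{thm:est}
The procedure $\Est(\alpha)$ returns a value in $\{-1,0,1\}$ with mean $z_\alpha$, in constant expected time.
\end{theorem}

\begin{proof}
The expected number of calls made directly by any one call is $\sum_J|c_J||J|\le\|P_\alpha\|/2\le1/4$. The expected number of calls at depth $j$ is thus at most $4^{-j}$, and the expected total is at most $4/3$. We store a pair as an array holding its first pinning, together with its location and the other spin there. By Theorem~\ref{thm:poly}, a recursive call changes $O(1)$ entries, which are restored on return. Each call therefore has constant cost.

Now let every call $\Est(e)$ at depth $j$ return the true value $z_e$ instead. By independence, Theorem~\ref{thm:poly} and induction on $j$, the modified output has mean $z_\alpha$. It lies in $[-1,1]$ and equals the actual output with probability at least $1-4^{-j}$. Letting $j\to\infty$ concludes the proof.
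\end{proof}

\begin{corollary}\label{cor:sample}
Given access to a pinning $\tau$ and a free vertex $v$, one can sample exactly from $\mu_v^\tau$ in constant expected time. One can sample exactly from $\mu$ in expected time $O(n)$.
\end{corollary}

\begin{proof}
For $c\ne1$, write $\rho_c$, $\tilde\rho_c$ and $\Est(c)$ for the quantities attached to the pair $((\tau,v=c),(\tau,v=1))$. Put $\rho_1=\tilde\rho_1=1$ and $\Est(1)=0$. Propose $c$ with probability proportional to $g_v^\tau(c)\tilde\rho_c$, and accept it with probability $(1+\eta\,\Est(c))/(1+\eta)$, which is at least $1/2$. Repeat until acceptance. By Theorem~\ref{thm:est}, the accepted spin has law proportional to $g_v^\tau(c)\rho_c$. This is $\mu_v^\tau$ by \eqref{eq:marg}. Sampling and pinning the vertices in turn gives the second claim.
\end{proof}

\subsection{Variance}
Many independent runs of $\Est(\alpha)$ repeat the same first few choices. It is cheaper to sum over these choices exactly and to subsample only what is left. Related savings are behind the algorithms of \cite{AFF25,CCLZ26}.

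\begin{theorem}\label{thm:var}
Let $\delta=1/\log_2(16K)$. For every pair $\alpha$ and every $N\ge1$, an unbiased estimate of $\rho_\alpha$ with variance at most $\rho_\alpha^2/N$ can be computed in expected time $O(N^{1-\delta})$.
\end{theorem}

\begin{proof}
Start from the polynomial $x_\alpha$, of norm $2$. In one round, replace one occurrence of a variable $x_e$ by $P_e$ in every nonconstant term, and expand. Terms need not be collected. The value at $z$ is unchanged. Since $\|x_e\|=2$ and $\|P_e\|\le1/2$, the sum of the norms of the nonconstant terms is divided by at least $4$. After $\ell$ rounds,
\begin{equation}\label{eq:unroll}
z_\alpha=a+\sum_jc_jz^{J_j},\qquad L:=\sum_j|c_j|\le4^{-\ell},
\end{equation}
where $a$ is known, there are at most $K^\ell$ indices $j$, and $1\le|J_j|\le1+M\ell$. Each pair involved is described by $O(\ell)$ changes to $\alpha$, so this takes time $O(\ell^3K^\ell)$.

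If $L=0$ we know $z_\alpha$. Otherwise draw $j$ with probability $|c_j|/L$ and form
\[
a+L\,\mathrm{sign}(c_j)\prod_{e\in J_j}\Est(e)
\]
with independent calls. This has mean $z_\alpha$, variance at most $L^2$ and expected cost $O(\ell^2)$. The average $\hat z$ of $K^\ell$ independent copies has variance at most $(16K)^{-\ell}$.

Take the least $\ell\ge1$ with $(16K)^\ell\ge N$. Then $K^\ell\le KN^{1-4\delta}$, so the total cost is $O(N^{1-\delta})$. We return $\tilde\rho_\alpha(1+\eta\hat z)$, whose variance is at most $\rho_\alpha^2/N$ because $\eta\tilde\rho_\alpha\le\rho_\alpha$.
\end{proof}

\subsection{Subquadratic counting by averaging}
We can now state our main result.

\begin{theorem}\label{thm:count}
Suppose that Assumptions~\ref{as:perm} and~\ref{as:infl} hold. There is $\delta=\delta(q,\Delta,\beta,C)>0$ such that, for every $\eps\in(0,1)$, one can compute in time
\[
O\!\left(n^{2-\delta}\,\eps^{-2+2\delta}\right)
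\]
a number $\hat Z$ satisfying $|\hat Z-Z|\le\eps Z$ with probability at least $3/4$. The same accuracy can be reached deterministically in time $(n/\eps)^{O(1)}$.
\end{theorem}

\begin{proof}
Let $N=16n/\eps^2$. Replace each $\rho_{i,c}$ with $c\neq1$ in \eqref{eq:prod} by an independent estimate from Theorem~\ref{thm:var}. The $n$ factors are independent and unbiased. Since the weights $g$ are nonnegative, each has relative variance at most $1/N$. Thus $\Ex\hat Z=Z$ and
\[
\frac{\mathrm{var}(\hat Z)}{Z^2}\le(1+1/N)^n-1\le\frac{\eps^2}8 .
\]
By Chebyshev's inequality, the error exceeds $\eps Z$ with probability at most $1/8$. The expected time is $O(nN^{1-\delta})$. Stopping after eight times this bound adds at most $1/8$ to the failure probability.

For the deterministic claim, use the constant $a$ of \eqref{eq:unroll} in place of $\hat z$, with the least $\ell$ such that $4^{-\ell}\le\eps/(2n)$. Since all residuals lie in $[-1,1]$, each factor of \eqref{eq:prod} has relative error at most $\eps/(2n)$.
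\end{proof}

As usual, the median of $O(\log(1/\gamma))$ independent runs fails with probability at most $\gamma$.

\subsection{Tightness}
Assumption~\ref{as:infl} is necessary for the local sampling result. We state this for positive factors, where every pinning has positive probability.

\begin{theorem}\label{thm:converse}
Suppose that all factors are positive, and drop Assumption~\ref{as:infl}. Consider an algorithm that learns a pinning by querying vertices, each query revealing whether the vertex is free and, if not, its spin. Suppose that for every $\tau$ and every free $v$ it samples exactly from $\mu_v^\tau$ with at most $m$ queries in expectation. Then $I_\alpha(V)\le m/b$ for every pair $\alpha$.
\end{theorem}

\begin{proof}
Fix $\tau$ and $v$, and let $p_u$ be the probability that $u$ is queried. For a free $u\ne v$, the runs on $\tau$ and on $(\tau,u=c)$ with the same random choices coincide unless $u$ is queried. Hence $|\mu_v^{\tau,u=c}(a)-\mu_v^\tau(a)|\le p_u$ for all spins $a,c$. By Bayes' rule,
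\[
|\mu_u^{\tau,v=a}(c)-\mu_u^\tau(c)|
=\frac{\mu_u^\tau(c)}{\mu_v^\tau(a)}\,|\mu_v^{\tau,u=c}(a)-\mu_v^\tau(a)|
\le\frac{\mu_u^\tau(c)\,p_u}{b}.
\]
So $\TV(\mu_u^{\tau,v=a},\mu_u^{\tau,v=a'})\le p_u/b$ for all $a,a'$. It remains to note that $\sum_up_u\le m$.
\end{proof}

For such systems, Theorem~\ref{thm:count} thus covers every case in which constant time samplers exist under all pinnings. We do not claim that the assumption is necessary for subquadratic counting itself.

\section{Examples}
We now combine Theorem~\ref{thm:count} with published bounds on total influence.

\begin{corollary}\label{cor:ex}
Fix $\Delta\ge3$ and one of the following models, with fixed parameters.
\begin{enumerate}\itemsep0ex
\item[(a)] The hard-core model with $0<\lambda<\lambda_c(\Delta)$.
\item[(b)] The Ising model with coupling $\theta$ such that $(\Delta-1)\tanh|\theta|<1$, in any uniform field.
\item[(c)] Matchings, with any activity $\lambda>0$.
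\item[(d)] Proper $q$-colorings with $q\ge11\Delta/6$, or with $q\ge1.809\Delta$ if $\Delta\ge125$.
\end{enumerate}
There is $\delta>0$ such that, on all graphs with $n$ vertices and maximum degree at most $\Delta$, the partition function can be approximated within $1\pm\eps$, with probability at least $3/4$, in time $O(n^{2-\delta}\eps^{-2+2\delta})$. Exact samples can be drawn in expected time $O(n)$.
\end{corollary}

\begin{proof}
We view (c) as a hard-core model on the line graph, which has $O(n)$ vertices and degree at most $2\Delta-2$. Rescaling the factors multiplies $Z$ by a known number. Assumption~\ref{as:perm} holds in (a) and (c) by leaving all free vertices unoccupied, in (b) because the factors are positive, and in (d) by greedy coloring.

For Assumption~\ref{as:infl} we use the following results, which hold on all graphs of maximum degree at most $\Delta$ and under all feasible pinnings. In cases (a) and (b), the sum of the absolute influences of one vertex on all others is bounded by a constant \cite{CLV20}. The same is true for the influences of one edge in case (c) \cite{CLV21a}. In case (d), two pinnings that differ at one vertex give measures at bounded transport distance. This is shown in \cite{CFG25}, from the couplings of \cite{CDM19,CV25}.

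Infeasible pinnings reduce to feasible ones. In (a) and (c), given a pair located at $v$, delete the other pinned vertices and the free vertices that they force to be unoccupied. What remains is the influence of $v$ in the same model on a subgraph. In (d), delete the edges between pinned vertices, which changes neither measure.
\end{proof}

For instance, $\lambda_c(5)=256/243>1$. Unweighted independent sets can therefore be counted approximately in subquadratic time up to maximum degree $5$, while the problem is NP-hard from degree $6$ on \cite{SS14}.

\section{Conclusion}
Our estimate of a partition function is built in three steps.
\begin{enumerate}\itemsep0ex
\item Express $Z$ through $O(n)$ ratios, and approximate each ratio from a neighborhood of constant size.
\item Expand each residual for $O(\log(n/\eps))$ rounds, using the equations of Theorem~\ref{thm:poly}.
\item Subsample the remainder of each expansion without bias, average, and substitute in \eqref{eq:prod}.
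\end{enumerate}
This is subquadratic for every permissive system of bounded degree and bounded total influence, and in particular for the hard-core model at every activity below the uniqueness threshold.

The saving $\delta$ given by our proof is very small and the constants are very large. Both deteriorate as $C$ or $\Delta$ grows, and we make no claim of practical efficiency. We do not know whether one value of $\delta$ works for all $\lambda<\lambda_c$. We also leave open the case where only the largest eigenvalue of the influence matrix is bounded, rather than its absolute row sums.

\appendix
\renewcommand{\theequation}{A-\arabic{equation}}
\renewcommand{\thetheorem}{A-\arabic{theorem}}
\renewcommand{\thesubsection}{A-\arabic{subsection}}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\section{Appendix}
\subsection{On the size of marginals}
The following standard bound uses only Assumption~\ref{as:perm}.

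\begin{theorem}\label{thm:marg}
There is $b=b(q,\Delta,\beta)>0$ such that $\mu_v^\tau(c)\ge b$ whenever $v$ is free and $g_v^\tau(c)>0$.
\end{theorem}

\begin{proof}
Let $(\pi,\pi')$ be a pair located at $v$, and let $F$ be the set of free neighbors of $v$. Summing first over the spins $\omega$ of the free vertices outside $F$, we get
\[
Z(\pi)=\sum_\omega h(\omega)Z(\pi,\omega),\qquad Z(\pi')=\sum_\omega h(\omega)Z(\pi',\omega).
\]
Here $h$ is the product of the factors that contain a free vertex but do not meet $F$. These do not contain $v$, which is why $h$ is the same in both sums. At most $\Delta2^\Delta$ cliques meet $F$, so by Assumption~\ref{as:perm} both $Z(\pi,\omega)$ and $Z(\pi',\omega)$ lie in $[\beta^{\Delta2^\Delta},q^\Delta]$. Every ratio is thus at most $\kappa=q^\Delta\beta^{-\Delta2^\Delta}$. A positive weight $g_v^\tau(c)$ lies in $[\beta^{2^\Delta},1]$, so \eqref{eq:marg} gives the claim with $b=\beta^{2^\Delta}/(q\kappa)$.
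\end{proof}

\subsection{On the influence at large distances}
We now prove the result on which Theorem~\ref{thm:decay} rests. If much influence reached far away, then exposing any annulus on the way would have to fail with substantial probability. We stop each exposure at a moment when the influence on the annulus is large compared with the probability of having failed. Doing so on many annuli accumulates more influence than Assumption~\ref{as:infl} allows.

\begin{theorem}\label{thm:tail}
For every $\gamma\in(0,1)$ there is an integer $r$, depending only on $\gamma$, $C$ and $\Delta$, such that every pair $\alpha$ located at a vertex $v$ satisfies
\[
I_\alpha(\{u:d(v,u)\ge r\})\le\gamma .
\]
\end{theorem}

\begin{proof}
Consider the exposure process of Subsection~\ref{ss:local} on an annulus, and a set $U$ disjoint from that annulus. After a failure, the total variation distances at the free vertices of $U$ sum to at most $2C$, by (E3). Hence (E2) and the convexity of $\TV$ give
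\begin{equation}\label{eq:loss}
\Ex I_{\alpha_t}(U)\ge I_\alpha(U)-2C\,p(t).
\end{equation}
By averaging, (E1) and \eqref{eq:loss} also hold from a random initial state. That state may have failed already, in which case it has zero influence and is not counted in $p(t)$.

\paragraph{Choice of constants.} Let
\[
L=\frac{4C^2}\gamma,\qquad L'=L+2C,\qquad \xi=\frac{\gamma}{8C}\,e^{-L'T},\qquad k=\lfloor C/\xi\rfloor+1 .
\]
Choose an integer $R_1$ with $C2^{-R_1}\le\gamma/4$, and put $R_i=2^{i-1}R_1$ and $r=2R_k$. The annuli $A_i=A(R_i)$, for $i\le k$, are disjoint from each other and from $U=\{u:d(v,u)\ge r\}$. Suppose for a contradiction that $I_\alpha(U)>\gamma$.

Starting from $\alpha$, we run the exposure process on $A_1,\ldots,A_k$ in turn, with fresh clocks, for deterministic times $t_1,\ldots,t_k\in[0,T]$. Let $\alpha^{(i)}$ be the state after stage $i$, with $\alpha^{(0)}=\alpha$. Let $p_i$ be the probability that a failure occurs during stage $i$, and let
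\[
\Phi_i=\Ex I_{\alpha^{(i)}}(A_1\cup\cdots\cup A_i).
\]
We will choose the times inductively so that
\begin{equation}\label{eq:ind}
\Phi_i\ge i\xi+L(p_1+\cdots+p_i).
\end{equation}
Since $\Phi_k\le C<k\xi$, this is the desired contradiction. The case $i=0$ is trivial, so assume \eqref{eq:ind} for $i-1$.

\paragraph{A full exposure of $A_i$ fails often.} Since $\Phi_{i-1}\le C$, we have $p_1+\cdots+p_{i-1}\le\gamma/(4C)$. Applying \eqref{eq:loss} to each earlier stage,
\[
\Ex I_{\alpha^{(i-1)}}(U)\ge\gamma-2C\cdot\frac{\gamma}{4C}=\frac\gamma2 .
\]
Run the process on $A_i$ from $\alpha^{(i-1)}$, and let $p(t)$ be the probability of a new failure by time $t$. By (E4), the expected influence on $U$ at time $T$ is at most $C2^{-R_i}\le\gamma/4$. So \eqref{eq:loss} yields $p(T)\ge\gamma/(8C)$.

\paragraph{Choice of $t_i$.} If we had $p'(t)<L'p(t)+\xi$ on all of $[0,T]$, then $p(0)=0$ and Gr\"onwall's inequality would give
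\[
p(T)\le\xi\,\frac{e^{L'T}-1}{L'}<\frac\gamma{8C}.
\]
Hence there is $t_i\in[0,T]$ with $p'(t_i)\ge L'p(t_i)+\xi$. We stop stage $i$ at this time, so that $p_i=p(t_i)$. By (E1), the expected influence of $\alpha^{(i)}$ on $A_i$ is $p'(t_i)$. By \eqref{eq:loss}, its expected influence on $A_1\cup\cdots\cup A_{i-1}$ is at least $\Phi_{i-1}-2Cp_i$. Therefore
\[
\Phi_i\ge\Phi_{i-1}-2Cp_i+L'p_i+\xi=\Phi_{i-1}+Lp_i+\xi,
\]
which gives \eqref{eq:ind} for $i$.
\end{proof}

\end{document}
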